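# Spectral Sparsification in Linear Work and Nearly Logarithmic Depth

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a randomized parallel algorithm that computes a $(1\pm\varepsilon)$ spectral sparsifier with $O(n\varepsilon^{-2}\log n)$ edges in $O(m)$ work and $O(\log n\,(\log\log n)^2)$ depth. The bounds hold for all densities, all $\varepsilon\in(0,1)$ and arbitrary positive weights. The algorithm solves no linear systems.

This improves the size, work and depth of the recent algorithm of Baumann and Zöcklein. It also improves the work and depth of solver-based algorithms with the same output size. The main new tool is a variant of random-shift clustering that rarely separates adjacent vertices, but usually separates any two vertices whose effective resistance exceeds a constant.

## 1. Introduction

Let $G$ be a weighted undirected graph with $n$ vertices, $m$ edges and Laplacian $L_G$. An *$\varepsilon$-sparsifier* is a reweighted subgraph $H$ with
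$$(1-\varepsilon)L_G\preceq L_H\preceq(1+\varepsilon)L_G.$$

Spielman and Srivastava [SS] obtained $O(n\varepsilon^{-2}\log n)$ edges by sampling according to leverage scores, which they estimate with a Laplacian solver. Baumann and Zöcklein [BZ], building on Kapralov and Panigrahy [KP], replaced the solver by low-diameter decompositions of random subgraphs. This costs a factor $\log^2 n$ in size.

The table lists the best previous bounds known to us. Constants are omitted, $W$ is the weight ratio, and $\dagger$ marks an omitted $\mathrm{poly}(\log\log n)$ factor. The first three rows are as stated in [BZ].

| Algorithm | Edges | Work | Depth | Uses a solver |
|---|---|---|---|---|
| [Kou, KPPS] | $n\varepsilon^{-2}\log^2n\log\log n$ | $m\varepsilon^{-2}\log^2n$ | $\varepsilon^{-2}\log^4n\log^*n$ | no |
| [BZ] | $n\varepsilon^{-2}\log^3n$ | $m\log n\log(nW)$ | $\log^2n\log^*n$ | no |
| [SS] with [SZ] | $n\varepsilon^{-2}\log n$ | $m\log^4n$ or $(m+n\log^5n)\log^2n$, $\dagger$ | $\log^2n\log\log n$ | yes |
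| [SS] with [JS] | $n\varepsilon^{-2}\log n$ | $m\log n$, $\dagger$ | sequential | yes |
| [KLP] | $n\varepsilon^{-2}\log n$ | $m+(n\varepsilon^{-2}\log^{10}n)^\dagger$ | sequential | yes |
| **This paper** | $n\varepsilon^{-2}\log n$ | $m$ | $\log n\,(\log\log n)^2$ | no |

Newer solvers reduce the exponent 10 in [KLP], but we know of no earlier linear-time bound that holds at all densities. Even for *cut* sparsifiers of this size, we know such a bound only for unweighted graphs [HP]. For weighted cut sparsifiers, Forster and de Vos [FV] give $O(m\min\{\alpha(n)\log(m/n),\log n\})$.

### Results

**Theorem 1.** Given a simple graph with arbitrary positive weights and $\varepsilon\in(0,1)$, a randomized CRCW PRAM algorithm computes, with high probability, an $\varepsilon$-sparsifier with $O(n\varepsilon^{-2}\log n)$ edges in $O(m)$ work and $O(\log n\,(\log\log n)^2)$ depth.

Write $\tau_G(e)$ for the leverage score of $e$, its weight times its effective resistance. The central lemma of [BZ] computes overestimates of these scores with sum $O(n\log^2n)$. We obtain the optimal order.

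**Theorem 2.** For the same inputs, one can compute, with high probability, numbers $\tilde\tau_e\ge\tau_G(e)$ with $\sum_e\tilde\tau_e=O(n)$. The work is $O((m+n\log n)\log\log n)$ and the depth is $O(\log n\,(\log\log n)^2)$.

Both results follow from a procedure that certifies that most edges have low leverage.

**Theorem 3 (filter).** There is an integer constant $C_0$ with the following property. Given a weighted multigraph with $n\le m\le n^2$ and an integer $1\le K\le n$, one can find, with high probability, a set of *accepted* edges such that:

- every accepted edge has leverage at most $C_0K^2n/m$;
- at most $C_0m/K$ edges are not accepted.

The work is $O(m+Kn\log n)$ and the depth is $O(\log n\log\log n)$.

We do not reach the optimal size $O(n\varepsilon^{-2})$ of [BSS]. The fastest algorithm we know for that size takes time $O(\varepsilon^{-3}[m\log^2n+n\log^3n(\log\log n)^4])$ [Vau]. Our constants are large, and we make no claim of practical efficiency.

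### Ideas and credit

As in [KP, BZ], we cluster random subgraphs and count how often each edge is separated. Those papers bound resistance by the length of a path, which loses logarithmic factors.

We instead run the random-shift clustering of Miller, Peng and Xu [MPX] with random arc lengths, and we compare arrival times as well as centres. If two vertices have large effective resistance, a low-energy potential separates them. Adding its gradient to the lengths barely changes their distribution, but it shifts the difference of the two arrival times. That difference therefore cannot be concentrated. This is a Mermin–Wagner type argument; see Chatterjee [Cha] for such arguments in first-passage percolation.

To handle weights, we contract along a minimum spanning forest of a second sample. Here we use the sampling lemma of Karger, Klein and Tarjan [KKT], with Chan's proof [Chan]. Restricting weight ranges by means of a spanning forest goes back at least to Benczúr and Karger [BK].

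Resistance clusterings without logarithmic loss were shown to exist by Alev, Anari, Lau and Oveis Gharan [AALO]. Peng, Sachdeva, Zhang and Zhao [PSZZ] recently extended this across weight scales, with an $m\,\mathrm{polylog}\,n$ algorithm for polynomially bounded weights. We do not use these results.

## 2. Preliminaries

Graphs may have parallel edges and loops. Loops have leverage $0$ and are ignored when counting degrees or edge ends. An edge has resistance $r_e=1/w_e$. The energy of a vertex function $\phi$ is
$$\mathcal E_G(\phi)=\sum_{e=uv}\frac{(\phi(u)-\phi(v))^2}{r_e}.$$

For $u\ne v$, the Dirichlet principle gives the effective resistance:
$$\frac1{R_G(u,v)}=\min\{\mathcal E_G(\phi):\phi(u)=1,\ \phi(v)=0\}.\tag{1}$$
Here $1/\infty=0$. Some minimizer takes values in $[0,1]$, and we call it a *unit potential*. For $e=uv$ we have $\tau_G(e)=R_G(u,v)/r_e\le1$.

Minimum spanning forests (MSFs) are taken with respect to resistance. For every $r$, the MSF edges of resistance at most $r$ have the same components as all edges of resistance at most $r$.

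"With high probability" (whp) means with failure probability at most any prescribed inverse polynomial in $n$. It covers both correctness and resource bounds.

**Sampling theorem** ([SS]; this form follows from the matrix Chernoff bound [Tro]). There is a constant $C_s\ge1$ such that the following holds for $\eta\in(0,1)$. Keep each edge independently with probability $q_e\ge\min\{1,C_s\tau_G(e)\eta^{-2}\log n\}$, and give it weight $w_e/q_e$. The result is an $\eta$-sparsifier whp.

**Model.** We use an arbitrary-CRCW PRAM with $\Theta(\log n)$-bit words and random words. The input is an edge list. We only need to read the binary exponent of a weight, assumed to fit in $O(1)$ words, and to multiply a weight by a power of two.

We use the following standard primitives on inputs of size $k$. Randomized calls are padded to size at least $n$, so their bounds hold whp.

- **$O(k)$ work and $O(\log k)$ depth:** prefix sums, Euler tours of forests and subtree sizes [JaJ]; sorting integers of size $O(k)$ [RR]; minimum spanning forests [PR]; preprocessing a forest for constant-time lowest common ancestor and level ancestor queries [SV, BV].
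- **$O(k\log k)$ work and $O(\log k)$ depth:** comparison sorting [JaJ].
- **$O(k)$ work and $O(\log\log k)$ depth:** finding a minimum [JaJ]; approximate prefix sums, and hence compaction and processor allocation up to constant factors [GZ].

## 3. A random labelling that detects resistance

Fix the constants $\Lambda=400$, $A=200\Lambda$ and $\Gamma=200A$. Let $H$ be a multigraph with unit resistances.

**Procedure Label$(H)$.** All random choices are independent.

1. Replace each non-loop edge by two opposite arcs. Give each arc a length $\ell$ with density $f(z)=30(z-1)^2(2-z)^2$ on $[1,2]$. This is the law of the median of five uniform points of $[1,2]$.
2. Give each vertex $c$ a shift $\delta_c=\Gamma(\gamma_c+\upsilon_c)$. Here $\Pr[\gamma_c=k]=2^{-k-1}$ for $k\ge0$, and $\upsilon_c$ is uniform in $[0,1)$.
3. Let $T(x)=\min_c(\operatorname{dist}_\ell(c,x)-\delta_c)$. The minimizer is the *centre* of $x$.
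4. Draw $U$ uniformly from $[0,\Lambda)$. The *band* of $x$ is $\lfloor(T(x)+U)/\Lambda\rfloor$. Vertices with the same centre and band form a *cell*.
5. Give each cell a uniform random bit. Output $\sigma(x)$, the bit of the cell of $x$.

**Lemma 4.**

(a) If $x$ and $y$ are adjacent, then $\Pr[\sigma(x)\ne\sigma(y)]\le0.005$.

(b) For all $x\ne y$, we have $\Pr[\sigma(x)\ne\sigma(y)]\ge0.49-3A/\sqrt{R_H(x,y)}$.

*Proof.* Let $\operatorname{gap}(x)$ be the difference between the two smallest values of $\operatorname{dist}_\ell(c,x)-\delta_c$. It is infinite if $x$ is isolated. We first bound it as in [MPX].

On $[k\Gamma,(k+1)\Gamma)$, a shift has density $2^{-k-1}/\Gamma$ and tail probability at least $2^{-k-1}$. Its hazard rate is therefore at most $1/\Gamma$. Hence
$$\Pr[\delta_c>\theta+a]\ge e^{-a/\Gamma}\Pr[\delta_c>\theta]$$
for all real $\theta$ and all $a\ge0$.

Given the lengths and the other shifts, $c$ is the centre of $x$ exactly when $\delta_c$ exceeds some threshold $\theta$. It is the centre with gap greater than $a$ exactly when $\delta_c>\theta+a$. Summing over $c$ gives
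$$\Pr[\operatorname{gap}(x)\le a]\le1-e^{-a/\Gamma}\le a/\Gamma.\tag{2}$$

*Part (a).* The distances from any vertex of their component to $x$ and to $y$ differ by at most $2$. So $|T(x)-T(y)|\le2$, and the centres agree if $\operatorname{gap}(x)>4$. The cells therefore differ with probability at most $4/\Gamma+2/\Lambda\le0.01$. Different cells receive different bits with probability $1/2$.

*Part (b).* Let $\phi$ be a unit potential with $\phi(x)=1$ and $\phi(y)=0$, and put $R=R_H(x,y)$. For $a\in[0,A]$ define new lengths
$$\ell^a(u\to v)=\ell(u\to v)+a(\phi(v)-\phi(u)).$$
Cycle lengths are unchanged, so distances remain well defined, and
$$\operatorname{dist}_{\ell^a}(c,z)=\operatorname{dist}_\ell(c,z)+a\phi(z)-a\phi(c).\tag{3}$$

We first show that $\ell^a$ and $\ell$ have nearly the same law. The function $g=\sqrt f$, extended by zero, is Lipschitz on $\mathbb R$, and
$$\int(g')^2=30\int_0^1(1-2z)^2\,dz=10.$$
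Thus $\|g(\cdot-\theta)-g\|_2^2\le10\theta^2$. Equivalently, the Hellinger affinity $\int g(z-\theta)g(z)\,dz$ is at least $1-5\theta^2$.

Affinities multiply over independent coordinates, and the squared displacements of the arcs sum to $2a^2/R$. So the affinity $\alpha$ of the two laws is at least $1-10a^2/R$. Their total variation distance is at most
$$\sqrt{1-\alpha^2}\le\sqrt{2(1-\alpha)}\le5A/\sqrt R.\tag{4}$$

Let $\mathcal A_a$ be the event that, under the lengths $\ell^a$ and the shifts $\delta$, the vertices $x,y$ have the same centre and their arrival times satisfy $|T^a(x)-T^a(y)|<\Lambda$. If $x,y$ share a cell, then $\mathcal A_0$ holds. By (4), for every $a\in[0,A]$,
$$\Pr[\mathcal A_0]\le\Pr[\mathcal A_a]+5A/\sqrt R.$$

Now take $a$ uniform in $[0,A]$. By (2), except with probability $2A/\Gamma$, both original gaps exceed $A$. Fix such a pair $(\ell,\delta)$. Since $a\phi(c)\in[0,A]$, equation (3) shows that neither centre depends on $a$.

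If the centres differ, $\mathcal A_a$ never holds. If they agree, (3) gives
$$T^a(x)-T^a(y)=T(x)-T(y)+a,$$
so $\mathcal A_a$ confines $a$ to an interval of length $2\Lambda$. Therefore
$$\Pr[\mathcal A_0]\le\frac{2A}\Gamma+\frac{2\Lambda}A+\frac{5A}{\sqrt R}=0.02+\frac{5A}{\sqrt R}.$$
The bits differ with probability at least $\frac12(1-\Pr[\mathcal A_0])$, which proves (b). ∎

**Lemma 5.** If $H$ has $k\le\mathrm{poly}(n)$ vertices and edges, then Label$(H)$ can be computed whp in $O(k+n)$ work and $O(\log n\log\log n)$ depth.

*Proof.* Whp all shifts are $O(\log n)$, so $-O(\log n)\le T(x)\le0$.

Truncate the lengths, the shifts and $U$ to $O(\log n)$ bits. This changes each value $\operatorname{dist}(c,x)-\delta_c$ by an arbitrarily small inverse polynomial. By (2) and the uniformity of $U$, whp no centre or band changes.

Bucket the vertices by $\lfloor-\delta_x\rfloor$ and use the recurrence
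$$T(x)=\min\Big\{-\delta_x,\ \min_{y\to x}\big(T(y)+\ell(y\to x)\big)\Big\}.$$
For increasing integers $i$, round $i$ settles the vertices with $T(x)\in[i,i+1)$. Its *candidates* are the unsettled vertices that lie in bucket $i$ or have a neighbour settled in round $i-1$ or $i-2$. Duplicates are removed by concurrent writes.

Each candidate evaluates the recurrence over its previously settled neighbours. If the value is below $i+1$, it settles and records the corresponding centre. This is correct by induction, because all lengths lie in $[1,2]$.

A vertex settles at most two rounds after any neighbour does, so it is a candidate $O(1)$ times. The total work is therefore linear. Each of the $O(\log n)$ rounds needs only allocation, compaction and minima, so it has depth $O(\log\log n)$.

Finally, each centre draws $O(1)$ random words, which supply one bit for each of the $O(\log n)$ bands. ∎

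## 4. Contracting along forests

Let $\mathcal P$ be a partition of the vertices. For a part $X$, put
$$\bar\phi(X)=\min_X\phi,\qquad \operatorname{osc}_X=\max_X\phi-\min_X\phi,$$
and let $\operatorname{Osc}_{\mathcal P}(\phi)=\sum_X\operatorname{osc}_X^2$. For $u\in X$ and $v\in Y$,
$$\big|(\phi(u)-\phi(v))-(\bar\phi(X)-\bar\phi(Y))\big|\le\max\{\operatorname{osc}_X,\operatorname{osc}_Y\}.\tag{5}$$

For an edge set $E'$, let $E'/\mathcal P$ be the graph with edges $E'$ and with the parts contracted. Suppose that all edges of $E'$ have resistance at least $\rho$, and that each part contains at most $\Delta$ of their ends. Then (5), summed over the edges, gives
$$\mathcal E_{E'/\mathcal P}(\bar\phi)\le2\mathcal E_{E'}(\phi)+\frac{2\Delta}\rho\operatorname{Osc}_{\mathcal P}(\phi).\tag{6}$$

**Lemma 6 (contraction).** Let the edges of $E'\subseteq E(G)$ have resistance at least $\rho$. Suppose each part of $\mathcal P$ contains at most $2d$ of their ends, and $\operatorname{Osc}_{\mathcal P}(\phi)\le(2\rho/d)\mathcal E_G(\phi)$ for all $\phi$. Then every $e\in E'$ satisfies
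$$\tau_G(e)\le20\,\tau_{E'/\mathcal P}(e)+4/d.$$

*Proof.* Let $e=uv$ be a non-loop edge with $u\in X$ and $v\in Y$, and let $\phi$ be its unit potential in $G$. By (6), $\mathcal E_{E'/\mathcal P}(\bar\phi)\le10\mathcal E_G(\phi)$. By (5) and (1),
$$1\le2(\bar\phi(X)-\bar\phi(Y))^2+2\operatorname{Osc}_{\mathcal P}(\phi)\le\Big(20R_{E'/\mathcal P}(X,Y)+\frac{4\rho}d\Big)\mathcal E_G(\phi).$$
Multiply by $R_G(u,v)/r_e$ and use $r_e\ge\rho$. ∎

**Lemma 7 (chunks).** Let $F$ be a forest with vertex loads $k_v\in[0,d]$, and let $\lambda>0$. The vertices of each tree can be partitioned into *chunks* so that the resulting partition $\mathcal P$ has these properties:

(i) Each chunk has load at most $2d$.

(ii) $\operatorname{Osc}_{\mathcal P}(\phi)\le2\lambda\mathcal E_F(\phi)$ for all $\phi$.

(iii) The trees with more than one chunk together have at most $2\sum_vk_v/d+4\sum_{f\in F}\min\{1,r_f/\lambda\}$ chunks.

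The construction uses only an Euler tour and prefix sums.

*Proof.* Follow an Euler tour of each tree with a counter that starts at $0$. At the first visit to $v$, record the counter as $z_v$ and then add $k_v/d$. On traversing an edge $f$, add $\min\{1,r_f/\lambda\}$. Vertices of the tree with equal $\lfloor z_v\rfloor$ form a chunk.

Between the first and last recordings of a chunk $X$, the counter grows by less than $1$. So the vertices of $X$ other than the last have total load below $d$, which gives (i).

For the same reason, this portion of the tour has total resistance below $\lambda$. By Cauchy–Schwarz, $\operatorname{osc}_X^2$ is at most $\lambda$ times the energy of the portion. The portions are disjoint and the tour uses each edge twice, which gives (ii).

A tree with final counter value $z$ has at most $z+1$ chunks. If it has more than one, then $z\ge1$, so it has at most $2z$. This gives (iii). ∎

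The next construction is standard; compare [GMT].

**Lemma 8 (pieces).** Let a rooted forest have $k$ nodes, each with at most two children, and let $b\ge1$ be an integer. In $O(k)$ work and $O(\log k)$ depth one can delete at most $6k/b$ edges so that every remaining component has at most $b$ nodes.

*Proof.* Let $q(v)=\lfloor\operatorname{size}(v)/b\rfloor$, where $\operatorname{size}(v)$ is the size of the subtree of $v$. Call $v$ *critical* if $q(v)\ge1$ and $q(v)>q(w)$ for every child $w$. Delete all edges at critical nodes.

The numbers $q(v)-\sum_wq(w)$, with $w$ ranging over the children of $v$, are nonnegative and sum to at most $k/b$. At a critical node, either this number is positive or both children have $q\ge1$. Nodes of the second kind are no more numerous than the minimal nodes with $q\ge1$, of which there are at most $k/b$. So there are at most $2k/b$ critical nodes, each with at most three edges.

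A critical node becomes a component by itself. Consider any other component, with top node $v$. If $q(v)=0$, it has fewer than $b$ nodes. Otherwise, descend through children with the same value of $q$ until reaching a critical node $z$. The component avoids the subtree of $z$, so it has at most $\operatorname{size}(v)-\operatorname{size}(z)<b$ nodes. ∎

## 5. Reducing weights and degrees

Assume $n\le m\le n^2$. Let $d=2^b$ be the least power of two that is at least $\max\{2,m/n\}$. Then $m/n\le d\le2m/n$.

**Proposition 9.** In $O(m+n\log n)$ work and $O(\log n)$ depth whp, one can build a multigraph $Q$ on the same edge set as $G$ such that:

- $Q$ has $N=O(n)$ vertices and maximum degree at most $2d$;
- all resistances in $Q$ lie in $\{1,2,4,\dots,2^{b-1}\}$;
- $\tau_G(e)=O(\tau_Q(e)+1/d)$ for every edge $e$.

*Proof.* Round the resistances to powers of two. This changes leverages by a constant factor. Below, any edge that becomes a loop is moved to a single dummy vertex and given resistance $1$. We also use the fact that rescaling a connected component does not change its leverages.

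**Step 1: polynomial weight ratio.** Let $h=\lceil3\log_2n\rceil$, so that $2^h\ge nm$. The *level* of $e$ is $\lfloor\log_2(r_e)/h\rfloor$. Compute an MSF $F$, and let $F_{\le s}$ consist of its edges of level at most $s$.

Form $G_s$ from the level-$s$ edges by contracting the components of $F_{\le s-2}$. Keep only the vertices that meet a non-loop edge.

Put $\rho=2^{sh}$. Every simple path in $F_{\le s-2}$ has resistance at most $n2^{(s-1)h}\le\rho/m$. By Cauchy–Schwarz, the partition into components has $\operatorname{Osc}(\phi)\le(\rho/m)\mathcal E_G(\phi)$. Lemma 6, with $m$ in place of $d$, gives
$$\tau_G(e)\le20\tau_{G_s}(e)+4/m.$$
Divide the resistances of $G_s$ by $\rho$ and take the disjoint union over $s$. All resistances now lie in $[1,2^h)$.

To count vertices, consider the distinct sets that occur as a component of some $F_{\le s}$. They form a laminar *hierarchy* with fewer than $2n$ nodes. Give each non-singleton the least level $s$ at which it occurs, and give singletons level $-\infty$.

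The ends of a level-$s$ edge are connected in $F_{\le s}$. Hence a node used in $G_s$ has a parent of level $s-1$ or $s$. Each node is therefore used at most twice, and the union has at most $4n$ vertices.

Given the hierarchy, an edge $uv$ of level $s$ is mapped in constant time. Let $Z$ be the lowest common ancestor of $u$ and $v$; its level is at most $s$. If its level is at most $s-2$, the edge becomes a loop. Otherwise the components of $u$ and $v$ in $F_{\le s-2}$ are children or grandchildren of $Z$, and level ancestor queries find them.

It remains to build the hierarchy. Root $F$. By pointer doubling, store for each vertex its $2^i$-th ancestors and the largest level on the path to each. One processor can then find $\operatorname{top}(v,s)$, the top vertex of the component of $v$ in $F_{\le s}$, in $O(\log n)$ time.

Name each hierarchy node by the pair (top vertex, level). The names are $(v,-\infty)$ for each vertex $v$, and $(\operatorname{top}(v,s),s)$ for each end $v$ of a level-$s$ edge of $F$. Sort the names lexicographically and remove duplicates.

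For each such end $v$, find by binary search the last name that is at most $(\operatorname{top}(v,s-1),s-1)$. This is the component of $v$ in $F_{\le s-1}$, and its parent is $(\operatorname{top}(v,s),s)$. Every parent pointer arises in this way. Building the hierarchy takes $O(n\log n)$ work and $O(\log n)$ depth.

**Step 2: bounded degree.** Split each vertex of degree $k$ into $\lceil k/d\rceil$ vertices of degree at most $d$. By (1), splitting cannot decrease the leverage of an edge. There are now at most $4n+2m/d\le6n$ vertices besides the dummy.

**Step 3: weight ratio below $d$.** Let *block* $i$ consist of the non-loop edges with resistance in $[d^i,d^{i+1})$. There are $O(\log n)$ blocks. Compute an MSF of the current graph.

For each $i$, apply Lemma 7 to the forest edges in blocks at most $i$. Use block-$i$ degrees as loads, and set $\lambda=d^{i-1}$. Form $Q_i$ from the block-$i$ edges by contracting the chunks. Lemma 6 applies with $\rho=d^i$. Rescale each $Q_i$ by $d^{-i}$, and let $Q$ be their disjoint union together with the dummy vertex.

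The ends of a block-$i$ edge lie in the same tree of the forest used for $i$. So only chunks in trees with more than one chunk can meet non-loop edges, and we discard the other chunks. A forest edge in block $i_0$ contributes at most
$$\sum_{i\ge i_0}\min\{1,d^{\,i_0+2-i}\}\le4$$
to the edge sums in Lemma 7(iii). Thus $N\le1+4m/d+16\cdot6n=O(n)$.

The loads are computed by one integer sort with key range $O(n\log n)$. Each block then costs $O(n)$ work, and all blocks run in parallel. Combining the leverage bounds of the three steps completes the proof. ∎

## 6. The filter: proof of Theorem 3

Since $1/d\le n/m$, Proposition 9 reduces the task to accepting all but $O(m/K)$ edges, while accepting only edges with $\tau_Q(e)=O(K^2n/m)$.

An edge of resistance $2^j$ in $Q$ has *class* $j$. From now on, the subscript $\le j$ restricts a forest to classes at most $j$. Put
$$D=2d,\qquad M=Kn,\qquad p=M/m,\qquad\text{so that }pD\le4K.$$

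### 6.1 The algorithm

One **trial** consists of four steps.

1. Draw a multiset $S_1$ of $M$ independent uniform edges of $Q$. Compute an MSF $F$ of $S_1$ on the vertices of $Q$, and root it.
2. Replace each vertex with $k\ge1$ children by a downward path of $k$ copies, joined by class-$0$ edges, and hang one child from each copy. Identify the vertex with its top copy. The resulting forest $F^*$ has at most $2N$ nodes. Apply Lemma 8 to obtain a forest $F^\circ$ whose components, the *pieces*, have at most $b$ nodes.
3. For each class $j$, apply Lemma 7 to $F^\circ_{\le j}$ with load bound $D$ and $\lambda=2^j$. The load of a vertex is its class-$j$ degree in $Q$, and extra copies have load $0$. Call the resulting parts *$j$-chunks*. Let $Q'$ be the multigraph whose vertex set is the disjoint union, over $j$, of the sets of $j$-chunks. Each class-$j$ edge of $Q$ becomes a unit-resistance edge between the $j$-chunks of its ends.
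4. Draw a fresh multiset $S_2$ of $M$ independent uniform edges. Let $H$ have the vertices of $Q'$ and the edges $S_2$, with multiplicity. Run Label$(H)$.

An edge is *cut* in the trial if its ends in $Q'$ receive different bits.

Run $t=\Theta(\log n)$ trials with independent randomness. Complete steps 1–3 of all trials before starting step 4. **Accept the edges that are cut in at most $t/5$ trials.**

### 6.2 One trial

In the next two lemmas the outcome of steps 1–3 is fixed, and probabilities refer to step 4.

**Lemma 10.** There is a constant $C_1$ with the following property. Let $e$ have leverage $\tau=\tau_Q(e)\ge C_1Kp$, and let $\phi$ be its unit potential in $Q$. If $\mathcal E_{S_1}(\phi)\le20p\,\mathcal E_Q(\phi)$, then $e$ is cut with probability at least $0.4$.

*Proof.* Let $j$ be the class of $e$, so that $2^j\mathcal E_Q(\phi)=1/\tau$. Extend $\phi$ to $F^*$ by giving all copies of a vertex the same value. The added edges then carry no energy.

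Let $Z$ be $\operatorname{Osc}(\phi)$ for the partition into $j$-chunks. By Lemma 7(ii),
$$Z\le2\cdot2^j\mathcal E_{S_1}(\phi)\le40p/\tau\le1/4,$$
provided $C_1\ge160$.

Define $\psi=\bar\phi$ on the $j$-chunks and $\psi=0$ on the other vertices of $Q'$. Let $X,Y$ be the ends of $e$ in $Q'$. By (5), $|\psi(X)-\psi(Y)|\ge1/2$. Hence $X\ne Y$, and (1) gives $1/R_H(X,Y)\le4\mathcal E_H(\psi)$.

Inequality (6), with $\Delta=2D$ and $\rho=2^j$, gives
$$\mathcal E_{Q'}(\psi)\le\frac2\tau+4DZ\le\frac{2+160pD}\tau\le\frac{642K}\tau.$$
Therefore $\mathbb E\,\mathcal E_H(\psi)=p\,\mathcal E_{Q'}(\psi)\le642/C_1$.

By Lemma 4(b) and Jensen's inequality, $e$ is cut with probability at least $0.49-6A\sqrt{642/C_1}$. This is at least $0.4$ for large $C_1$. ∎

Call a class-$j$ edge *spanned* if its ends are connected by edges of $S_1$ of class at most $j$.

**Lemma 11.** For every fixed edge set $B$, the expected number of edges of $B$ that are both spanned and cut is at most $0.01|B|+O(n/p)$.

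*Proof.* Call a $j$-chunk *live* if it is not an entire component of $F^*_{\le j}$. A live chunk is of one of two kinds.

- It lies in a tree of $F^\circ_{\le j}$ with more than one chunk. Sum Lemma 7(iii) over $j$. A forest edge of class $i$ contributes $\sum_{j\ge i}2^{i-j}\le2$, so there are at most $4m/D+16N$ such chunks.
- It is an entire tree of $F^\circ_{\le j}$ and contains an end of an edge deleted in step 2. There are at most $24N/b$ such chunks for each of the $b$ classes.

So the total number of live chunks is $N'=O(n)$.

The ends of a spanned class-$j$ edge are connected in $F_{\le j}$, and hence in $F^*_{\le j}$. Either they lie in one chunk, and the edge is never cut, or they lie in two different live chunks. Let $B'$ be the set of spanned edges of $B$ of the second type.

For a $0/1$ labelling $\chi$ of the live chunks, let $c(\chi)$ count the edges of $B'$ whose ends have different labels. Let $\hat c(\chi)$ count the draws in $S_2$ that are such edges. For fixed $\chi$,
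$$\mathbb E\,e^{-\hat c(\chi)}=\Big(1-(1-e^{-1})\frac{c(\chi)}m\Big)^M\le e^{-pc(\chi)/2}.$$
There are $2^{N'}$ labellings, so Jensen's inequality gives
$$\mathbb E\max_\chi\Big(\frac p2c(\chi)-\hat c(\chi)\Big)\le\ln\sum_\chi\mathbb E\,e^{pc(\chi)/2-\hat c(\chi)}\le N'.$$

Now let $\sigma$ be the output of Label$(H)$. Given $S_2$, Lemma 4(a) shows that each drawn edge is cut with probability at most $0.005$. Hence $\mathbb E\,\hat c(\sigma)\le0.005p|B'|$. It follows that $\mathbb E\,c(\sigma)\le0.01|B|+2N'/p$. ∎

### 6.3 Correctness

Each whp statement below follows from Hoeffding's inequality over the $t$ trials and a union bound over the edges.

**Accepted edges have low leverage.** Suppose $\tau_Q(e)\ge C_1Kp=C_1K^2n/m$, and let $\phi$ be the unit potential of $e$. We have $\mathbb E\,\mathcal E_{S_1}(\phi)=p\,\mathcal E_Q(\phi)$. By Markov's inequality, the hypothesis of Lemma 10 holds in each trial with probability at least $0.95$. Whp it holds in at least $0.9t$ trials.

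Condition on such an outcome of steps 1–3. The events that $e$ is cut are then independent across trials, and their probabilities sum to at least $0.36t$. So whp $e$ is not accepted.

**Few edges are often unspanned.** Consider $M+1$ independent uniform draws. Call a draw *essential* if its ends are not connected by other draws of class at most its own.

The essential draws form a forest, since a draw of largest class on a cycle is not essential. By symmetry, the last draw is essential with probability at most $N/M$. Equivalently,
$$\sum_e\Pr[e\text{ is not spanned}]\le N/p.$$
Let $B_1$ contain the edges for which this probability exceeds $0.05$. Then $|B_1|\le20N/p$. Whp every edge outside $B_1$ is unspanned in at most $0.1t$ trials.

**Few edges are often spanned and cut.** Condition on steps 1–3 of all trials. Let $B_2$ contain the edges whose probability of being spanned and cut, averaged over the trials, exceeds $0.05$. Averaging Lemma 11 over the trials gives
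$$0.05|B_2|\le0.01|B_2|+O(n/p),$$
so $|B_2|=O(n/p)$. Whp every edge outside $B_2$ is spanned and cut in at most $0.1t$ trials.

Thus whp every edge outside $B_1\cup B_2$ is accepted, and $|B_1\cup B_2|=O(n/p)=O(m/K)$.

### 6.4 Work and depth

Compute all class degrees once, by integer sorting. A uniform edge can be drawn with $O(1)$ random words, up to negligible total variation error. Steps 1 and 2 cost $O(Kn)$ work per trial and $O(\log n)$ depth. One processor can list a piece by traversing it from its top node.

Our goal is to compute, for each vertex $v$ of $Q$ and each class $j$, a string $\beta(v,j)\in\{0,1\}^t$. Its $i$-th bit is the label of the $j$-chunk of $v$ in trial $i$.

These strings occupy $O(1)$ words each. The number of trials that cut a class-$j$ edge $uv$ is the number of ones in $\beta(u,j)\oplus\beta(v,j)$. A table of size $O(\sqrt n)$ gives this count in constant time. So once the strings are known, all edges are tested in $O(m)$ work.

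**Case $d\ge\log^2n$.** Process each pair (piece, class) sequentially, and then apply Lemma 5. A trial costs $O(Kn+nb)$ work, and assembling the strings costs $O(nbt)$ in total. Since $b,t=O(\log n)$, we have $nbt=O(n\log^2n)=O(m)$.

**Case $d<\log^2n$.** Now $b=O(\log\log n)$, and we avoid the factor $b$ by table lookup.

Pack the $b$ class degrees of each vertex into $O(b^2)$ bits, once for all trials. The *descriptor* of a piece lists its shape, its edge classes and these packed degrees. It has $O(b^3)=o(\log n)$ bits and is assembled in time proportional to the size of the piece.

With a fixed rule for choosing Euler tours, the descriptor determines all chunks of the piece. Each chunk has a local name (class, index), and there are at most $b^2$ such names. Precompute three tables:

1. (descriptor, node, class) $\mapsto$ the local name of that node's chunk;
2. (descriptor, node, $b^2$ chunk labels) $\mapsto$ the $b$ labels of the chunks containing that node;
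3. ($b\times b$ bit matrix, $j$) $\mapsto$ its $j$-th column.

The tables have $2^{O(b^3)}=n^{o(1)}$ entries, each computable in $\mathrm{poly}(b)$ time.

In a trial, table 1 maps the $2M$ ends of $S_2$ to chunks. To give these *touched* chunks names in $[2M]$, each end writes its own index at the address of its chunk and reads back the winner. Only written cells are read, so no initialization is needed. Apply Lemma 5 to the touched chunks.

Every untouched chunk is isolated in $H$, so its label is an independent uniform bit. Each piece therefore draws one word of $b^2$ random bits and overwrites the bits of its touched chunks. After sorting the touched chunks by piece, this takes $O(Kn)$ work and $O(b^2)$ further depth. Table 2 then gives each vertex its $b$ labels in constant time.

Finally, each vertex processes the trials in groups of $b$. For each group it packs the $b$ rows of labels into a matrix, extracts the columns with table 3, and appends them to the strings $\beta(v,j)$. This takes $O(b)$ time per group, and so $O(t)$ time per vertex.

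In both cases the total work is $O(m+Kn\log n)$. The depth is dominated by Lemma 5 and is $O(\log n\log\log n)$. This proves Theorem 3. ∎

## 7. Proofs of the main theorems

### Proof of Theorem 1

Let $G_0=G$. Write $m_i$ for the number of edges of $G_i$, and put
$$x_i=\frac{m_i\varepsilon^2}{n\log n}.$$
If $x_i$ is at most a sufficiently large constant $x^*$, output $G_i$. It then has $O(n\varepsilon^{-2}\log n)$ edges.

Otherwise, run one *phase*. Set $K_i=\lfloor x_i^{1/5}\rfloor$ and $\eta_i=\varepsilon/K_i$, and apply Theorem 3 to $G_i$ with parameter $K_i$. Let $q_i$ be the least integer power of two that is at least $C_0C_s/K_i$. We have $q_i\le1$ when $x^*$ is large.

Keep every unaccepted edge. Keep each accepted edge independently with probability $q_i$, and divide its weight by $q_i$. Call the result $G_{i+1}$.

Whp every accepted edge satisfies
$$C_s\tau_{G_i}(e)\eta_i^{-2}\log n\le\frac{C_0C_sK_i^4}{x_i}\le\frac{C_0C_s}{K_i}\le q_i.$$
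By the sampling theorem, $G_{i+1}$ is an $\eta_i$-sparsifier of $G_i$ whp.

Since $q_im_i\ge n\log n$, a Chernoff bound shows that whp
$$m_{i+1}\le C_0m_i/K_i+2q_im_i=O(m_i/K_i).$$
Thus $x_{i+1}=O(x_i^{4/5})$. For large enough $x^*$, the executed phases therefore satisfy
$$x_{i+1}\le x_i^{5/6},\qquad m_{i+1}\le m_i/2,\qquad K_{i+1}\le K_i/2,\qquad K_i\ge4.$$

*Error.* These bounds give $\sum_i\eta_i\le\varepsilon/2$. Hence $\prod_i(1-\eta_i)\ge1-\varepsilon$ and $\prod_i(1+\eta_i)\le e^{\varepsilon/2}\le1+\varepsilon$. The output is an $\varepsilon$-sparsifier of $G$.

*Work.* We have $K_in\log n\le x_in\log n\le m_i$, so phase $i$ costs $O(m_i)$. The total is $O(m)$.

*Depth.* Since $x_0\le n$, there are $O(\log\log n)$ phases. Each has depth $O(\log n\log\log n)$. ∎

### Proof of Theorem 2

Start with $\tilde\tau_e=1$, and write $\sum_e\tilde\tau_e=yn$. While $y$ exceeds a sufficiently large constant, perform the following round.

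Replace each edge $e$ by $k_e=\lceil m\tilde\tau_e/(yn)\rceil$ parallel copies of weight $w_e/k_e$. The new graph has $m'\in[m,2m]$ edges and the same Laplacian, so each copy has leverage $\tau_G(e)/k_e$. Apply Theorem 3 with a parameter $K$ chosen below. The filter only needs the new weights up to a constant factor.

If some copy of $e$ is accepted, set $\tilde\tau_e=k_eC_0K^2n/m$. This is a valid overestimate, and these new values sum to at most $2C_0K^2n$.

Every other edge keeps its old value, which is at most $k_eyn/m$. These edges have at most $C_0m'/K$ copies in total, so their values sum to at most $2C_0yn/K$. Hence the new value of $y$ is at most
$$2C_0(K^2+y/K).$$

If $m\ge n\log^2n$, take $K=\lceil y^{1/3}\rceil$. The new value is $O(y^{2/3})\le y^{3/4}$. Moreover $Kn\log n=O(m)$, because $y\le m/n$.

If $m<n\log^2n$, take $K=8C_0$. Then $y$ starts below $\log^2n$ and at least halves in each round.

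In either case there are $O(\log\log n)$ rounds, each with $O(m+n\log n)$ work and $O(\log n\log\log n)$ depth. ∎
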